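\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}

\newcommand{\K}{\mathscr{K}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\hop}{\mathscr{H}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\gop}{\mathscr{G}}
\newcommand{\pop}{\mathscr{P}}
\newcommand{\aop}{\mathscr{A}}
\newcommand{\rop}{\mathscr{R}}
\newcommand{\Om}{\Omega}
\newcommand{\sOm}{\boldsymbol{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddb}{\mathrm{i}\partial\bar{\partial}}
\newcommand{\ric}{\mathsf{Ric}}
\newcommand{\riem}{\mathsf{Rm}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\rea}{\mathbb{R}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hOm}{\widehat{\Omega}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
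\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{K\"ahler Metrics with Constant Cahen--Gutt Moment Map\\
on Blow-Ups of Arbitrary Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that every compact K\"ahler manifold of complex dimension at least three has a blow-up at finitely many points that carries a K\"ahler metric whose Levi-Civita connection has constant Cahen--Gutt moment map. Moreover, in these dimensions every compact K\"ahler manifold is a Gromov--Hausdorff limit of such metrics. The proof has two parts. The first is the construction of an asymptotically Euclidean solution of this sixth order equation on the blow-up of $\com^{n}$, and the proof that it is nondegenerate. The second is a gluing theorem in which the number of points tends to infinity and the initial metric satisfies no equation. The gluing theorem applies also to the scalar curvature, and shows that every compact K\"ahler manifold of dimension at least two has a blow-up at points carrying a K\"ahler metric of constant scalar curvature.
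\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification:} 53D20; 53C55; 53C05; 53D55

\section{Introduction}

A \textit{symplectic connection} on a symplectic manifold $(M,\Om)$ is an affine connection without torsion for which $\Om$ is parallel. These connections form an infinite-dimensional affine space $\mathbb{S}(M,\Om)$ with a translation invariant symplectic form $\sOm$, and a basic problem is to find distinguished points in it. M.~Cahen and S.~Gutt \cite{CG} found a moment map $\K\colon\mathbb{S}(M,\Om)\to C^{\infty}(M)$ for the Hamiltonian diffeomorphisms. A connection is \textit{moment constant} if $\K(\nabla)$ is constant, and \textit{moment flat} if $\K(\nabla)=0$.

In \cite{Fox}, D.~Fox joined $\K$ and the Ricci tensor into a single moment map for a larger Lie algebra. From its square he obtained a family of equations having at one end the preferred connections of F.~Bourgeois and M.~Cahen \cite{BC}, and at the other the \textit{critical} connections, the stationary points of $\int_{M}\K(\nabla)^{2}$. On a compact manifold $\int_{M}\K(\nabla)$ is a characteristic number, so moment constant connections are absolute minima of this functional. They have a second meaning in deformation quantization. As L.~La Fuente-Gravy showed \cite{LFG1}, $\nabla$ is moment constant exactly when its Fedosov star product is closed through third order, that is, when $\int_{M}(f\ast g-g\ast f)=O(\nu^{4})$ for all functions $f$ and $g$.

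The most studied symplectic connections are the Levi-Civita connections of K\"ahler metrics. For them, constancy of $\K$ is a determined elliptic equation, of sixth order in the K\"ahler potential:
\begin{gather}\label{maineq}
\K=2\Delta S+|\riem|^{2}-|\ric|^{2}=\text{constant}.
\end{gather}
Here $S$ is the scalar curvature. The theory of \eqref{maineq} has been modeled on that of constant scalar curvature metrics. La Fuente-Gravy found an obstruction of Futaki type \cite{LFG2}. A.~Futaki and H.~Ono proved that the reduced automorphism algebra of a solution with nonnegative Ricci curvature is reductive \cite{FO}. A stability condition is proposed in \cite{FLG}, and a Kempf--Ness framework is given in \cite{DFR}. These works concern necessary conditions for existence. The compact solutions known to me are all locally homogeneous, so that $\K$ is constant for a trivial reason. In \cite{Foxcrit}, Fox showed that the Ricci-flat metric on a K3 surface is not critical, and read this and related results as evidence that critical K\"ahler connections are rare.

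Here it is proved that they exist in every bimeromorphic class of compact K\"ahler manifolds of dimension at least three. The precise statement (Theorem~\ref{maintheorem} and Corollary~\ref{cgcorollary}) is the following. \textit{Let $(M,\Om)$ be any compact K\"ahler manifold of complex dimension $n\geq3$, and let $c>\max_{M}\K(\Om)$. There are blow-ups $\hM_{j}$ of $M$ at finite sets of points, and K\"ahler forms $\hOm_{j}$ on them, such that}
\begin{gather}\label{summary}
\K(\hOm_{j})=c,\qquad (\hM_{j},\hOm_{j})\longrightarrow(M,\Om)\quad\text{\textit{in the Gromov--Hausdorff sense}}.
\end{gather}
Nothing is assumed about the curvature, the automorphisms, or the stability of $M$, and the solutions are not locally homogeneous. Thus in these dimensions \eqref{maineq} restricts neither the fundamental group, nor the Kodaira dimension, nor the shape of the metric at any fixed scale.

The method descends from that of C.~Arezzo and F.~Pacard \cite{AP}, who blow up a fixed number of points on a manifold that already has constant scalar curvature (see also \cite[Chapter~8]{Sz}). Two further ingredients are needed.

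The first is a moment flat substitute for the Burns--Simanca metric on the blow-up of $\com^{n}$. Its nondegeneracy is not a formal matter. The Hermitian form associated with $\sOm$ is indefinite, and the usual remedy \cite{LFG1,FO} is nonnegative Ricci curvature, which no nonflat complete asymptotically Euclidean metric has. Lemma~\ref{kernellemma} uses instead the reality of the linearized operator to discard half of the Fourier modes, and Hardy inequalities to treat the others.

The second is a way of starting from a metric that is not an approximate solution. A small exceptional divisor acts on its surroundings like a positive point source of $\K$. A fine net of them acts like a positive density, which can be made equal to $c-\K(\Om)$. The picture is that of homogenization in a perforated domain \cite{CM}. No homogenized operator has to be inverted, however. The sizes of the divisors are treated as unknowns, and they absorb the slowly varying part of every error. This makes the estimates independent of the number of points.

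\begin{Remark}
The second ingredient works for the scalar curvature too, and the two equations are treated together. Corollary~\ref{csckcorollary} answers affirmatively the folklore question whether every compact K\"ahler manifold acquires a constant scalar curvature K\"ahler metric when enough points are blown up. For ruled surfaces this is a theorem of J.~Kim, C.~LeBrun, and M.~Pontecorvo \cite{KLP}. The corollary is recorded as a by-product, with no claim of priority.
\end{Remark}

\begin{Remark}
The K\"ahler classes in \eqref{summary} are produced by the proof and are not prescribed. The existence problem for \eqref{maineq} in a given class is not settled here. Neither is the analogue of \eqref{summary} for $n=2$, where the local model does not exist (Remark~\ref{surfaceremark}).
\end{Remark}

Section~\ref{prelimsection} fixes conventions and computes the linearization of \eqref{maineq}. Section~\ref{modelsection} constructs the local model and proves its nondegeneracy. Section~\ref{netsection} contains the linear estimate on a net. The gluing is carried out in Section~\ref{gluingsection}.

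\section{Preliminaries}\label{prelimsection}

\subsection{}
Manifolds are connected and of complex dimension $n$. For a K\"ahler form $\Om=\mathrm{i}g_{a\bar b}dz^{a}\wedge d\bar z^{b}$, write $\Delta=g^{a\bar b}\partial_{a}\partial_{\bar b}$, $R_{a\bar b}=-\partial_{a}\partial_{\bar b}\log\det g$, and $S=g^{a\bar b}R_{a\bar b}$. Thus $\Delta$ and $S$ are half of their Riemannian counterparts. In a unitary frame, $|\ric|^{2}=\sum|R_{a\bar b}|^{2}$ and $|\riem|^{2}=\sum|R_{a\bar bc\bar d}|^{2}$; these are a half and a quarter of the Riemannian squared norms. Integrals are taken against $\Om^{n}/n!$. The $(1,0)$ and $(0,1)$ parts of the Levi-Civita connection are $D$ and $\bar D$. For a function $u$, the tensor $D^{j}u$ is symmetric.

The Cahen--Gutt moment map is
\begin{gather*}
\K(\nabla)=\nabla^{i}\nabla^{j}R_{ij}-\tfrac12R^{ij}R_{ij}+\tfrac14R^{ijkl}R_{ijkl},
\end{gather*}
where the indices are real and are moved using $\Om$ \cite[Section~4.2]{Fox}. For a K\"ahler metric it is written $\K(\Om)$. Invariance of the curvature under the complex structure and the contracted Bianchi identity give the expression in \eqref{maineq}.

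\subsection{}
Throughout, $\F$ denotes one of two operators: either $\F=\K$ and $\ell=3$, or $\F=-S$ and $\ell=2$. It is assumed that $n\geq\ell$. Put
\begin{gather*}
e=2\ell-2,\qquad\kappa=2n-e\geq2.
\end{gather*}
In holomorphic coordinates, $\F(\Om)$ is a smooth function of the $e$-jet of $g_{a\bar b}$, and $\F(t^{2}\Om)=t^{-e}\F(\Om)$. The linearization $L_{\Om}u=\frac{d}{dt}\big|_{t=0}\F(\Om+t\,\ddb u)$ is elliptic, with the principal symbol of $(\ell-1)(-\Delta)^{\ell}$. At the flat form $\Om_{0}=\ddb|z|^{2}$ it equals $L_{0}=(\ell-1)(-\Delta)^{\ell}$. The standard fundamental solution $\Gamma$ of $L_{0}$ is a positive multiple of $|z|^{2\ell-2n}$ if $n>\ell$, and of $-\log|z|$ if $n=\ell$.

\subsection{}
Let $\hop(v)$ be the Lie derivative of $\nabla$ along the Hamiltonian vector field of $v$. For real functions with compact support, the moment map property and its equivariance read
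\begin{gather}\label{momentproperty}
\int v\,\delta_{\Pi}\K=\sOm(\hop(v),\Pi),\qquad \sOm(\hop(u),\hop(v))=\int\{u,v\}\K,
\end{gather}
where $\sOm(\alpha,\beta)=\int\alpha_{ijk}\beta^{ijk}$ and $\delta_{\Pi}$ is the variation along $\Pi$ (see \cite{CG}, or Theorem~4.1 and the proof of Lemma~6.2 in \cite{Fox}). The next lemma is in substance contained in \cite{LFG1,FO}. A proof is included to fix the constants.

\begin{Lemma}\label{hessianlemma}
Let $\F=\K$, and suppose that $\K(\Om)$ is constant. If $u$ and $v$ are complex functions, one of which has compact support, then
\begin{gather}\label{hessian}
\int(L_{\Om}u)\bar v=2\int\big(\langle D^{3}u,D^{3}v\rangle+3\,\ric(D^{2}u,D^{2}v)\big),
\end{gather}
where $\ric(k,k')=\sum R_{a\bar c}k_{cb}\overline{k'_{ab}}$ in a unitary frame. In particular $L_{\Om}$ is formally self-adjoint.
\end{Lemma}

\begin{proof}
Let $k$ be a symmetric $(2,0)$ tensor with $Dk$ symmetric. When the Riemannian metric varies by $k+\bar k$, its Levi-Civita connection varies by a tensor $\Pi(k)$ with
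\begin{gather*}
\Pi(k)_{ab}{}^{\bar c}=\tfrac12\nabla_{c}k_{ab},\qquad\Pi(k)_{ab}{}^{c}=-\tfrac12\nabla_{\bar c}k_{ab}
\end{gather*}
in a unitary frame. Raising an index with $\Om$ produces opposite factors $\pm\mathrm{i}$ for barred and unbarred indices. A symmetric cubic tensor has three equal blocks of type $(2,1)$. Hence $\sOm(\Pi(k),\Pi(k'))$ is a universal nonzero multiple of $\operatorname{Im}Q(k,k')$, where
\begin{gather*}
Q(k,k')=\int\big(3\langle\bar Dk,\bar Dk'\rangle-\langle Dk,Dk'\rangle\big).
\end{gather*}

Let $u$ and $v$ be real with compact support. Then $\hop(v)=\pm\Pi(2\mathrm{i}D^{2}v)$. Subtracting from the variation $\ddb u$ the Lie derivative along $\frac12\operatorname{grad}u$ leaves $\Om$ fixed and changes the connection by $\Pi(-D^{2}u)$. This subtraction does not affect the variation of $\K$, since $\K$ is constant. By \eqref{momentproperty}, $\int vL_{\Om}u$ is a universal multiple of $\operatorname{Re}Q(D^{2}u,D^{2}v)$, and $\operatorname{Im}Q(D^{2}u,D^{2}v)=0$. The flat case shows that the multiple is $1$. Therefore $\int(L_{\Om}u)\bar v=Q(D^{2}u,D^{2}v)$, for complex functions as well. Finally, the Ricci identity gives
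\begin{gather*}
\int\langle\bar Dk,\bar Dk'\rangle=\int\big(\langle Dk,Dk'\rangle+2\,\ric(k,k')\big).\qedhere
\end{gather*}
\end{proof}

\subsection{}\label{fredholmsection}
Let $X$ be the blow-up of $\com^{n}$ at the origin, and fix $\alpha\in(0,1)$. The space $C^{j,\alpha}_{\delta}(X)$ comprises the locally $C^{j,\alpha}$ functions whose scale invariant $C^{j,\alpha}$ norms on the annuli $R\leq|z|\leq2R$ are $O(R^{\delta})$. Give $X$ an asymptotically Euclidean metric. Let $L$ be a formally self-adjoint elliptic operator of order $2\ell$ whose coefficients approach those of $L_{0}$ at a power rate, in all the scale invariant norms.

The following facts are standard (see \cite{LM}, and \cite{MP} for H\"older spaces). The indicial roots of $L_{0}$ are integers, and none lies in the open interval $(2\ell-2n,0)$. If $\delta$ is not an indicial root, then $L\colon C^{2\ell,\alpha}_{\delta}\to C^{0,\alpha}_{\delta-2\ell}$ is Fredholm, and its image is the annihilator of the kernel of $L$ in weight $2\ell-2n-\delta$. The kernel does not change as the weight varies in an interval free of indicial roots.

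\section{A moment flat metric on the blow-up of $\com^{n}$}\label{modelsection}

In this section $m=n-1$, and $n\geq3$ unless otherwise stated.

\subsection{}
The momentum form of Calabi's ansatz is used; see \cite{HS}. On $\com^{n}\setminus\{0\}$ let $\eta=\ddb\Phi(t)$, where $t=\log|z|^{2}$. Put $\tau=\Phi_{t}$, regard $\varphi=\Phi_{tt}$ as a function of $\tau$, and denote $d/d\tau$ by a prime. Suppose that $\varphi$ is smooth on $[1,\infty)$, positive for $\tau>1$, and $O(\tau)$, with
\begin{gather}\label{bc}
\varphi(1)=0,\qquad\varphi'(1)=1.
\end{gather}
Then $dt=d\tau/\varphi$ defines such a metric, $\tau$ is a smooth function of $|z|^{2}\in[0,\infty)$ with positive derivative, and $\eta$ extends to a K\"ahler form on $X$. Set
\begin{gather*}
\psi=1-\varphi/\tau,\qquad P=\tau^{m}\varphi.
\end{gather*}
The volume form is a constant times $\tau^{m}d\tau$ times the measure on the unit sphere, and $\Delta f=\tau^{-m}(Pf')'$ for radial $f$. Take a unitary frame in which the index $0$ is radial and $1\leq a,b,c,d\leq m$ are horizontal. Up to symmetries, the nonzero components of the curvature are
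\begin{gather*}
R_{0\bar00\bar0}=(\tau\psi)'',\qquad R_{0\bar0a\bar b}=\psi'\delta_{ab},\qquad
R_{a\bar bc\bar d}=\tfrac{\psi}{\tau}(\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{cb}).
\end{gather*}
The radial and horizontal eigenvalues of the Ricci tensor are therefore
\begin{gather}\label{ricci}
\rho_{0}=-\varphi''+m\psi',\qquad\rho_{1}=\psi'+n\psi/\tau.
\end{gather}

\begin{Lemma}
With $\N(P)=P'^{2}-2PP''+mn\tau^{-2}P^{2}$, there holds
\begin{gather}\label{kradial}
\tau^{m}\K(\eta)=\big(\tau^{-m}\N(P)-n\tau^{m}\big)''.
\end{gather}
\end{Lemma}

\begin{proof}
Let $w=\tau^{n}\psi=\tau^{n}-P$, so that $S=\tau^{-m}w''$. From the curvature components,
\begin{gather*}
\tau^{m}\big(|\riem|^{2}-|\ric|^{2}\big)=-m\big(\tau^{n}\psi'^{2}+n\tau^{n-2}\psi^{2}\big)'
=-m\big(\tau^{-n}w'^{2}\big)'+mn\big(\tau^{-n-1}w^{2}\big)''.
\end{gather*}
Also $2\tau^{m}\Delta S=(2PS')'$, and
\begin{gather*}
2PS'=\big(2PS-2nw'+\tau^{-m}w'^{2}\big)'+m\tau^{-n}w'^{2}.
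\end{gather*}
Hence $\tau^{m}\K$ is the second derivative of $2PS-2nw'+\tau^{-m}w'^{2}+mn\tau^{-n-1}w^{2}$. Substituting $w=\tau^{n}-P$ gives \eqref{kradial}.
\end{proof}

The conditions \eqref{bc} imply $\N(P)=1$ and $\N(P)'=0$ at $\tau=1$. Given \eqref{bc}, the equation $\K(\eta)=0$ is thus equivalent to
\begin{gather}\label{ode}
\N(P)=G,\qquad G=n\tau^{2m}-(n^{2}-1)\tau^{n}+mn\tau^{m}.
\end{gather}
Here $G(1)=1$ and $G'=mn\tau^{n-2}\big(2\tau^{m}-(n+1)\tau+m\big)$. The last factor is convex, vanishes at $1$, and has derivative $n-3$ there. So $G$ is positive and nondecreasing on $[1,\infty)$.

\begin{Lemma}\label{odelemma}
The equation \eqref{ode} has a solution that is smooth on $[1,\infty)$, is positive for $\tau>1$, and satisfies \eqref{bc}, $\psi\geq0$, $P'\geq0$, and
\begin{gather}\label{psiexp}
\psi=\tfrac{n+1}{4}\tau^{2-n}+O(\tau^{1-n})\qquad\text{as}\quad\tau\to\infty.
\end{gather}
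This expansion can be differentiated any number of times.
\end{Lemma}

\begin{proof}
Write $P=\tau^{n}v^{2}$ and $s=\log\tau$, and denote $d/ds$ by a dot. Then \eqref{ode} becomes
\begin{gather}\label{vode}
\ddot v+m\dot v=\tfrac{n}{4}v-\tfrac14gv^{-3},\qquad g=\tau^{-2m}G,
\end{gather}
where $0<\inf g$ and $g\leq n$. The right side increases with $v$, so the comparison principle holds. For small $c>0$ the function $v_{-}=c(1-\exp(-s))^{1/2}$ is a subsolution, because $v_{-}^{3}(nv_{-}-4\ddot v_{-}-4m\dot v_{-})=O(c^{4})$ uniformly. The constant $1$ is a supersolution, and for large $C$ so is $Cs^{1/2}$ on $(0,C^{-2}]$. Solve \eqref{vode} on $[1/j,j]$ with the boundary values of $v_{-}$, and let $j\to\infty$ along a subsequence. There results a solution on $(0,\infty)$ with $v_{-}\leq v\leq\min(1,Cs^{1/2})$. In particular $\psi=1-v^{2}\geq0$, and $P$ is comparable to $\tau-1$ near $1$.

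Differentiating \eqref{ode} gives
\begin{gather}\label{third}
P'''=mn\tau^{-1}(P/\tau)'-G'/(2P).
\end{gather}
The last term is bounded near $1$, since $G'(1)=0$. So $P$ is $C^{2}$ up to $\tau=1$, and then \eqref{ode} gives $P'(1)=1$. If $P$ is $C^{j}$, then $G'/P$ is $C^{j-1}$, and \eqref{third} shows that $P$ is $C^{j+2}$. Hence $P$ is smooth and \eqref{bc} holds.

The function $y=P^{1/2}$ solves $4y^{3}y''=mn\tau^{-2}y^{4}-G$, vanishes at $1$, and tends to infinity. Were it not monotone, it would have a local maximum at some $\tau_{1}$ and a lower local minimum at some $\tau_{2}>\tau_{1}$. But then
\begin{gather*}
mn\,y(\tau_{1})^{4}\leq\tau_{1}^{2}G(\tau_{1})\leq\tau_{2}^{2}G(\tau_{2})\leq mn\,y(\tau_{2})^{4},
\end{gather*}
a contradiction. So $P'\geq0$.

The bounded nonnegative function $x=1-v$ satisfies
\begin{gather*}
\ddot x+m\dot x=\tfrac n4(v^{-3}-v)-\tfrac14(n-g)v^{-3}.
\end{gather*}
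Since $v^{-3}-v\geq4x$, there holds $\ddot x+m\dot x-nx\geq-C\tau^{2-n}$ for $s\geq1$. The operator on the left annihilates $\tau$ and $\tau^{-n}$, and sends $\tau^{2-n}$ to $-2m\tau^{2-n}$. Comparison with $C'\tau^{2-n}+c\tau$, for arbitrarily small $c>0$, gives $x=O(\tau^{2-n})$. As $2(n-2)\geq n-1$, it follows that
\begin{gather*}
\ddot x+m\dot x-nx=-\tfrac14(n^{2}-1)\tau^{2-n}+O(\tau^{1-n}).
\end{gather*}
By variation of constants, $x=\frac{n+1}{8}\tau^{2-n}+O(\tau^{1-n})$, with the corresponding expansion for $\dot x$. Differentiating the equation for $x$ gives the higher derivatives. This proves \eqref{psiexp}.
\end{proof}

Henceforth $\eta$ is the moment flat metric given by Lemma~\ref{odelemma}, the constant of integration in $t$ being chosen so that $\tau/|z|^{2}\to1$.

\begin{Remark}\label{surfaceremark}
The derivation of \eqref{ode} is valid for $n=2$, but then $\tau^{-2}G\to-1$. For an asymptotically Euclidean metric, $\tau^{-2}\N(P)\to2$. So the blow-up of $\com^{2}$ has no such moment flat metric invariant under $U(2)$.
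\end{Remark}

\subsection{}
The next lemma is the main point of this section.

\begin{Lemma}\label{kernellemma}
If $L_{\eta}u=0$ on $X$ and $u=O(|z|^{5/2-n})$, then $u=0$.
\end{Lemma}

\begin{proof}
By elliptic estimates $\nabla^{j}u=O(|z|^{5/2-n-j})$. Taking for $v$ in \eqref{hessian} a sequence of cutoffs of $u$ gives
\begin{gather}\label{qzero}
\int_{X}\big(|D^{3}u|^{2}+3\,\ric(D^{2}u,D^{2}u)\big)=0.
\end{gather}
The spaces of harmonic polynomials of bidegree $(p,q)$ are irreducible and pairwise inequivalent under $U(n)$, and together they span a dense space of functions on the sphere. So it suffices to treat a radial function times one such polynomial $Y(z,\bar z)\neq0$. Because $L_{\eta}$ is real, $u$ can be replaced by $\bar u$, and it can be assumed that
\begin{gather*}
k=q-p\geq0.
\end{gather*}
Write $u=f(\tau)|z|^{-2p}Y(z,\bar z)$. On the line $z=sz_{0}$, where $s\in\com$ and $|z_{0}|=1$, this equals $f(\tau)\bar s^{k}Y(z_{0},\bar z_{0})$. It is smooth in $s$, so $f$ is smooth on $[1,\infty)$.

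Let $\zeta_{b}=\partial\Phi/\partial\bar z^{b}=\tau z^{b}/|z|^{2}$. Since $\partial_{a}\zeta_{b}=g_{a\bar b}$, the formula for the Christoffel symbols gives $D^{2}\zeta_{b}=0$. Also $D\bar z^{b}=0$. Now
\begin{gather*}
u=f(\tau)\tau^{-p}Y(\zeta,\bar z),\qquad\tau=\textstyle\sum_{b}\zeta_{b}\bar z^{b},
\end{gather*}
so $D^{j}u$ is obtained by differentiating $j$ times in $\zeta$ with $\bar z$ held fixed. At the point $(R,0,\dots,0)$ use the variables $\tau=R\zeta_{0}$ and $\xi_{a}=R\zeta_{a}$, $1\leq a\leq m$. There $\xi=0$, and the covectors $D\tau$ and $D\xi_{a}$ are orthogonal, with squared norms $\varphi$ and $\tau$. The function to be differentiated is
\begin{gather*}
R^{k}\sum_{l}f_{l}(\tau)Y_{l}(\xi),\qquad f_{l}=\tau^{-l}f,
\end{gather*}
where $Y_{l}$ is a homogeneous polynomial of degree $l$ that does not depend on $R$. Consider the components of $D^{j}u$ whose first $l$ indices are horizontal and whose other indices are radial. It follows that the sum of their squared moduli, averaged over a sphere, is
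\begin{gather*}
c_{l}|z|^{2k}\tau^{l}\varphi^{j-l}\big|f_{l}^{(j-l)}\big|^{2},
\end{gather*}
where the constants $c_{l}\geq0$ do not depend on $j$, and $c_{0}>0$.

Put $W=|z|^{2k}\tau^{m}$, so that $W'/W=m/\tau+k/\varphi$. Then \eqref{qzero} reads
\begin{gather}\label{sumzero}
c_{0}I_{0}+3c_{1}I_{1}+3c_{2}I_{2}+c_{3}\int_{1}^{\infty}W\tau^{3}|f_{3}|^{2}\,d\tau=0,
\end{gather}
where terms with $c_{l}=0$ are omitted, and
\begin{gather*}
I_{0}=\int_{1}^{\infty}W\varphi^{2}\big(\varphi|f_{0}'''|^{2}+3\rho_{0}|f_{0}''|^{2}\big)d\tau,\qquad
I_{1}=\int_{1}^{\infty}W\tau\varphi\big(\varphi|f_{1}''|^{2}+(\rho_{0}+\rho_{1})|f_{1}'|^{2}\big)d\tau,\\
I_{2}=\int_{1}^{\infty}W\tau^{2}\big(\varphi|f_{2}'|^{2}+\rho_{1}|f_{2}|^{2}\big)d\tau.
\end{gather*}
For a weight $\sigma$ and a real function $\gamma$, expanding $\int\sigma\varphi|h'+\gamma h/\varphi|^{2}\geq0$ gives
\begin{gather}\label{hardy}
\int_{1}^{\infty}\sigma\varphi|h'|^{2}\,d\tau\geq\int_{1}^{\infty}\sigma V|h|^{2}\,d\tau,\qquad
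V=\gamma'+\gamma\Big(\frac{\sigma'}{\sigma}-\frac{\gamma}{\varphi}\Big),
\end{gather}
provided $\sigma\gamma|h|^{2}$ vanishes at both ends. This is so in the three cases below. In each, $\gamma$ is bounded and $\sigma\gamma$ vanishes at $\tau=1$. Moreover, $c_{l}\sigma|h|^{2}$ is at most $\tau^{m}$ times the spherical mean of $|D^{2}u|^{2}$, so is $O(\tau^{-1/2})$.

For $I_{2}$ take $h=f_{2}$, $\sigma=W\tau^{2}$, and $\gamma=\varphi/\tau$. Then $V\geq\gamma'=-\psi'$, and by \eqref{ricci}, $V+\rho_{1}\geq n\psi/\tau\geq0$.

For $I_{1}$ take $h=f_{1}'$, $\sigma=W\tau\varphi$, and $\gamma=\varphi\sigma'/\sigma=\varphi'+n\varphi/\tau+k$. Then $V=\varphi''-n\psi'$, and $V+\rho_{0}+\rho_{1}=n\psi/\tau\geq0$.

For $I_{0}$ take $h=f''$, $\sigma=W\varphi^{2}$, and $\gamma=\frac32\varphi'+\frac{m}{2}\varphi/\tau+k$. Then $\sigma'/\sigma-\gamma/\varphi=P'/(2P)$. In terms of $\varphi$, equation \eqref{ode} is
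\begin{gather*}
2\varphi\varphi''-\varphi'^{2}+2m\varphi\varphi'/\tau-3m\varphi^{2}/\tau^{2}=-\tau^{-2m}G,
\end{gather*}
and therefore
\begin{align*}
V+3\rho_{0}&=-\frac32\varphi''+\frac{3\varphi'^{2}}{4\varphi}-\frac{3m\varphi'}{2\tau}
+\frac{m(m+10)\varphi}{4\tau^{2}}+\frac{kP'}{2P}
=\frac{3G}{4\tau^{2m}\varphi}+\frac{mn\varphi}{4\tau^{2}}+\frac{kP'}{2P}>0.
\end{align*}
Thus every term of \eqref{sumzero} is nonnegative, and $f''=0$. Since $u$ decays and $k\geq0$, the affine function $f$ is zero.
\end{proof}

\subsection{}
The properties needed for gluing are now collected, for both choices of $\F$. From here on
\begin{gather*}
\delta=2\ell-2n+\tfrac12.
\end{gather*}

\begin{Theorem}\label{modeltheorem}
For $n\geq\ell$ there is a K\"ahler form $\eta$ on $X$ with $\F(\eta)=0$ such that:
\begin{enumerate}\itemsep=0pt
\item Off the exceptional divisor $\eta=\Om_{0}+\ddb\Psi$, where $\Psi=-\mathsf{c}\,\Gamma+O(|z|^{-\kappa})$ at infinity, with all derivatives, and $\mathsf{c}>0$.
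\item The operator $L_{\eta}\colon C^{2\ell,\alpha}_{\delta}(X)\to C^{0,\alpha}_{\delta-2\ell}(X)$ has a bounded right inverse.
\end{enumerate}
\end{Theorem}

\begin{proof}
For $\F=\K$ take the metric constructed above. For $\F=-S$ take the Burns--Simanca metric (see \cite{AP,Sz}), given by $\tau^{n}\psi=(n-1)\tau-(n-2)$. In both cases $\psi=A\tau^{-\kappa/2}+O(\tau^{-\kappa/2-1})$ with $A>0$. Integrating $dt=d\tau/\varphi$ gives
\begin{gather*}
\Psi_{t}=\tau-|z|^{2}=(2A/\kappa)|z|^{2-\kappa}+O(|z|^{-\kappa}).
\end{gather*}
Since $2-\kappa=2\ell-2n$, one more integration proves the first claim.

By Section~\ref{fredholmsection}, the second claim holds if $L_{\eta}$ has no kernel in weight $-1/2$. When $n>\ell$, an element $u$ of this kernel lies also in weight $\delta$. So in all cases $u=O(|z|^{\ell-n-1/2})$. For $\F=\K$, Lemma~\ref{kernellemma} applies. For $\F=-S$ the argument is the usual one. There $L_{\eta}=(D^{2})^{\ast}D^{2}$, so $D^{2}u=0$. Taking $u$ real, its $(1,0)$ gradient is a holomorphic vector field that decays at infinity. It vanishes by the theorems of Hartogs and Liouville, and so $u=0$.
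\end{proof}

\section{The polyharmonic equation modulo sources on a net}\label{netsection}

\subsection{}
Fix a compact K\"ahler manifold $(M,\Om)$, and for small $\ep>0$ let $\Om_{\ep}=\ep^{-2}\Om$. Distances, integrals, and H\"older norms on $M$ now refer to $\Om_{\ep}$. Constants are independent of $\ep$, and $o(1)$ refers to $\ep\to0$. Composing the charts of a finite atlas with affine maps gives, around each point, \textit{standard} holomorphic coordinates $z$, defined for $|z|<4$, in which
\begin{gather}\label{standard}
\Om_{\ep}=\Om_{0}+A,\qquad A(0)=0,\qquad\partial^{j}A=O(\ep^{j})\quad\text{for}\quad j\geq1.
\end{gather}
Let $\Lambda=(\ell-1)(-\Delta)^{\ell}$, where $\Delta$ is the Laplacian of $\Om_{\ep}$. In standard coordinates, the coefficients of both $\Lambda$ and $L_{\Om_{\ep}}$ differ from those of $L_{0}$ by $O(\ep)$, with all derivatives.

Let $p_{1},\dots,p_{N}$ be a maximal set of points with mutual distances at least $10$. Then $N$ is comparable to $\ep^{-2n}$. Partition $M$ into Voronoi cells $V_{i}$, so that $B(p_{i},5)\subset V_{i}\subset B(p_{i},10)$. The volumes of the cells are bounded above and below, and the balls $B(p_{i},10)$ have bounded overlap. Let $z_{i}$ be standard coordinates at $p_{i}$. The sets $\{|z_{i}|<3\}$ lie in the disjoint balls $B(p_{i},5)$.

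Fix a smooth function $\chi$ on $\com^{n}$ equal to $1$ for $|z|\leq1$ and to $0$ for $|z|\geq2$. Then
\begin{gather}\label{betadef}
L_{0}(\chi\Gamma)=\delta_{0}-\beta,
\end{gather}
where $\delta_{0}$ is the Dirac mass, and $\beta$ is smooth, is supported in $1\leq|z|\leq2$, and has integral $1$. Define $\beta_{i}=\beta(z_{i})\,\Om_{0}^{n}/\Om_{\ep}^{n}$. Then $\int_{M}\beta_{i}=1$ and $\beta_{i}=\beta(z_{i})+O(\ep)$.

\subsection{}
The inverse of $\Lambda$ on functions of mean zero has norm tending to infinity as $\ep\to0$. Modulo the functions $\beta_{i}$, however, $\Lambda$ has a uniformly bounded right inverse.

\begin{Lemma}\label{netlemma}
For each $\vartheta>0$ there is $C_{\vartheta}$ such that, for all small $\ep$, there are linear maps $\gop\colon C^{0,\alpha}(M)\to C^{2\ell,\alpha}(M)$ and $\lambda_{i}\colon C^{0,\alpha}(M)\to\rea$ satisfying
\begin{gather*}
\Lambda\gop f=f-\sum_{i}\lambda_{i}(f)\beta_{i},\qquad\|\gop\|\leq C_{\vartheta},\qquad
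\Big|\lambda_{i}(f)-\int_{V_{i}}f\Big|\leq\vartheta\sup|f|.
\end{gather*}
\end{Lemma}

\begin{proof}
Let $\aop f=\sum_{i}\big(\int_{V_{i}}f\big)\beta_{i}$. Let $H=\exp(T\Delta)$ be the heat operator, with kernel $H(x,y)$. The Ricci curvature of $\Om_{\ep}$ is bounded below by $-C\ep^{2}$, so the Li--Yau inequality \cite{LY} has the form
\begin{gather*}
|\nabla_{y}H|^{2}/H\leq C_{1}\partial_{T}H+C(T^{-1}+\ep^{2})H.
\end{gather*}
Integrate in $y$. Since $\int H(x,y)\,dy=1$ for all $T$, the Cauchy--Schwarz inequality gives
\begin{gather*}
\int_{M}|\nabla_{y}H(x,y)|\,dy\leq C(T^{-1}+\ep^{2})^{1/2}.
\end{gather*}
The function $(1-\aop)f$ is the sum of the functions $1_{V_{i}}f-\big(\int_{V_{i}}f\big)\beta_{i}$. The $i$th of these is supported in $B(p_{i},10)$, has integral zero, and is bounded by $C\sup|f|$. Applying the $L^{1}$ Poincar\'e inequality to $H(x,\cdot)$ on each ball and summing gives
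\begin{gather}\label{heatsmall}
\sup|H(1-\aop)f|\leq C(T^{-1}+\ep^{2})^{1/2}\sup|f|.
\end{gather}

The operator $1-(1-H)^{\ell}$ is a polynomial in $H$ without constant term, and $H$ has norm $1$ on $C^{0}(M)$. By \eqref{heatsmall}, the operator $Z=(1-(1-H)^{\ell})(1-\aop)$ has arbitrarily small norm on $C^{0}(M)$ if $T$ is fixed large and $\ep$ is small. Put $\tilde f=(1-Z)^{-1}f$ and $\lambda_{i}(f)=\int_{V_{i}}\tilde f$. For suitable $T=T(\vartheta)$ the last estimate of the lemma holds. Moreover,
\begin{gather*}
f-\aop\tilde f=(1-H)^{\ell}(1-\aop)\tilde f,\qquad 1-H=-\Delta\int_{0}^{T}\exp(t\Delta)\,dt.
\end{gather*}
Hence
\begin{gather*}
\gop f=\frac{1}{\ell-1}\Big(\int_{0}^{T}\exp(t\Delta)\,dt\Big)^{\ell}(1-\aop)\tilde f
\end{gather*}
solves the required equation, and $\sup|\gop f|\leq CT^{\ell}\sup|f|$. The Schauder estimates in standard coordinates give the bound on $\gop$.
\end{proof}

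\section{Moment constant metrics on blow-ups}\label{gluingsection}

\subsection{}
Fix $h\in C^{\infty}(M)$ such that $b=h-\F(\Om)$ is positive. The $C^{0,\alpha}$ norm of $b$ is bounded independently of $\ep$. By Lemma~\ref{netlemma}, there can be fixed $\vartheta$ and $0<\mu_{-}<\mu_{+}$ so that, for all small $\ep$ and all $i$,
\begin{gather}\label{weights}
2\mu_{-}\leq\lambda_{i}(b)\leq\tfrac12\mu_{+}.
\end{gather}
Let $\pi\colon\hM\to M$ be the blow-up at $p_{1},\dots,p_{N}$, with exceptional divisors $E_{i}$. For $\mu\in[\mu_{-},\mu_{+}]^{N}$, define lengths $a$ and $a_{i}$ by
\begin{gather*}
a^{\kappa}=\ep^{e},\qquad\mathsf{c}\,a_{i}^{\kappa}=\ep^{e}\mu_{i}.
\end{gather*}
The positivity of $\mathsf{c}$ is used here. The ratios $a_{i}/a$ lie in a fixed compact subinterval of $(0,\infty)$. All estimates below are uniform in $\mu$ and $i$.

Let $\Psi_{i}=a_{i}^{2}\Psi(z_{i}/a_{i})$, adjusted by an additive constant when $n=\ell$, so that
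\begin{gather}\label{psii}
\Psi_{i}=-\ep^{e}\mu_{i}\Gamma(z_{i})+O(\ep^{e}a^{2})\qquad\text{for}\quad\tfrac14\leq|z_{i}|\leq3,
\end{gather}
with all derivatives. The form $\eta_{i}=\Om_{0}+\ddb\Psi_{i}$ is a rescaled copy of $\eta$. Define
\begin{gather*}
\Om_{\mu}=\Om_{\ep}+\sum_{i}B_{i},\qquad B_{i}=\ddb\big(\chi(z_{i})\Psi_{i}\big).
\end{gather*}
Near $E_{i}$ this equals $\eta_{i}+\pi^{\ast}A_{i}$, where $A_{i}$ is as in \eqref{standard}. So it extends smoothly to $\hM$, and it is a K\"ahler form for small $\ep$. Its class is $\pi^{\ast}[\Om_{\ep}]-2\pi\sum a_{i}^{2}[E_{i}]$.

\subsection{}
Define $r\colon\hM\to[a,1]$ to be $\max(a,|z_{i}|)$ where $|z_{i}|\leq1$, and $1$ elsewhere. Call a point $x$ \textit{inner} if $|z_{i}(x)|\leq a$ for some $i$, and \textit{outer} otherwise. Attach to each point a chart, independent of $\mu$, as follows. At an outer point take standard coordinates centered at $x$, divided by $r(x)$, on the ball of radius $1/10$. At an inner point take one of a fixed finite family of charts of $X$, in the variable $z_{i}/a$. In the chart at $x$, the form $r(x)^{-2}\Om_{\mu}$ is uniformly positive and bounded in every $C^{j}$.

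For a function $f$, let $[f](x)$ be its $C^{0,\alpha}$ norm in the chart at $x$. For a $(1,1)$-form $k$, let $\langle k\rangle(x)$ be the $C^{e,\alpha}$ norm of $r(x)^{-2}k$ in that chart. Give $C^{0,\alpha}(\hM)$ the norm
\begin{gather*}
\|f\|=\sup r^{2n-1/2}[f].
\end{gather*}
Since $r\leq1$, there holds $\|\pi^{\ast}f\|\leq C\|f\|_{C^{0,\alpha}(M)}$. By \eqref{standard}, \eqref{psii}, and Theorem~\ref{modeltheorem}, where $|z_{i}|\leq5/2$,
\begin{gather}\label{sizes}
\langle\pi^{\ast}A_{i}\rangle+\langle\Om_{\mu}-\eta_{i}\rangle\leq C\ep r,\qquad\text{and at outer points}\quad
\langle B_{i}\rangle\leq C(a/r)^{\kappa}=C\ep^{e}r^{-\kappa}.
\end{gather}
The operator $\F$ is homogeneous and is a smooth function of the $e$-jet of the metric. Therefore its first two differentials satisfy
\begin{gather}\label{tame}
[d\F(k)]\leq Cr^{-e}\langle k\rangle,\qquad[d^{2}\F(k,k')]\leq Cr^{-e}\langle k\rangle\langle k'\rangle,
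\end{gather}
at any form that, after division by $r(x)^{2}$, is uniformly positive and bounded in $C^{e,\alpha}$ in the chart. The relation $e+\kappa=2n$ is used repeatedly.

\begin{Lemma}\label{errorlemma}
There holds $\big\|\F(\Om_{\mu})-\ep^{e}\pi^{\ast}\F(\Om)-\ep^{e}\sum_{i}\mu_{i}\beta_{i}\big\|=o(\ep^{e})$.
\end{Lemma}

\begin{proof}
Since $\F(\Om_{\ep})=\ep^{e}\F(\Om)$, the function is supported in the sets $|z_{i}|\leq2$. At an outer point, integrate $d^{2}\F(A_{i},B_{i})$ over the forms $\Om_{0}+sA_{i}+tB_{i}$, $0\leq s,t\leq1$, which are uniformly positive there. As $\F(\Om_{0})=0$, \eqref{sizes} and \eqref{tame} give
\begin{gather*}
[\F(\Om_{\mu})-\F(\Om_{\ep})-\F(\Om_{0}+B_{i})]\leq C\ep^{e+1}r^{1-2n}.
\end{gather*}
The term $\F(\Om_{0}+B_{i})$ vanishes for $|z_{i}|\leq1$, because $\F(\eta_{i})=0$. For $|z_{i}|\geq1/4$ it equals $L_{0}(\chi\Psi_{i})+O(\ep^{2e})$, which by \eqref{betadef} and \eqref{psii} is $\ep^{e}\mu_{i}\beta_{i}+o(\ep^{e})$.

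At an inner point, comparison with $\eta_{i}$ gives $[\F(\Om_{\mu})]\leq C\ep a^{1-e}=C\ep^{e+1}a^{1-2n}$. There the term $\ep^{e}\pi^{\ast}\F(\Om)$ contributes $O(\ep^{e}a^{2n-1/2})$ to the norm.
\end{proof}

Write $L_{\mu}$ for the linearization of $\F$ at $\Om_{\mu}$.

\begin{Lemma}\label{liftlemma}
For $v\in C^{2\ell,\alpha}(M)$,
\begin{gather*}
\langle\ddb\pi^{\ast}v\rangle\leq C\|v\|_{C^{2\ell,\alpha}},\qquad
\|L_{\mu}\pi^{\ast}v-\pi^{\ast}\Lambda v\|\leq C\big(\ep+a^{\kappa-1/2}\big)\|v\|_{C^{2\ell,\alpha}}.
\end{gather*}
\end{Lemma}

\begin{proof}
Normalize $v$ to have norm $1$. In the chart at $x$, the derivatives of $\pi$ of each positive order are $O(r(x))$. This gives the first estimate. At outer points, \eqref{sizes} and \eqref{tame} give $[L_{\mu}v-L_{\Om_{\ep}}v]\leq Ca^{\kappa}r^{-2n}$, while $[L_{\Om_{\ep}}v-\Lambda v]\leq C\ep$. At inner points, both $[L_{\mu}\pi^{\ast}v]$ and $[\pi^{\ast}\Lambda v]$ are at most $Ca^{-e}=Ca^{\kappa}r^{-2n}$. Multiply by $r^{2n-1/2}$ and use $r\geq a$.
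\end{proof}

\begin{Lemma}\label{parametrixlemma}
There are linear maps $\pop\colon C^{0,\alpha}(\hM)\to C^{2\ell,\alpha}(\hM)$ and $\nu_{i}\colon C^{0,\alpha}(\hM)\to\rea$, depending continuously on $\mu$, such that
\begin{gather*}
\langle\ddb\pop f\rangle\leq Cr^{1/2-\kappa}\|f\|,\qquad|\nu_{i}(f)|\leq C\|f\|,\qquad
\Big\|L_{\mu}\pop f-f+\sum_{i}\nu_{i}(f)\beta_{i}\Big\|\leq o(1)\|f\|.
\end{gather*}
\end{Lemma}

\begin{proof}
In the variable $z_{i}/a$, the forms $a^{-2}\eta_{i}$ belong to a family of rescalings of $\eta$, parametrized by $a_{i}/a$ in a compact interval. Their linearizations are a norm continuous family of operators between the fixed spaces of Theorem~\ref{modeltheorem}, and each has a right inverse. Right inverses can be chosen continuously near each parameter value, and then over the whole interval by a partition of unity. Fix such a choice.

Apply this right inverse to $f_{i}=\chi(4z_{i})f$, regarded as a function on $X$. Since $\delta-2\ell=1/2-2n$, scaling back yields a solution of $L_{\eta_{i}}u_{i}=f_{i}$ whose $C^{2\ell,\alpha}$ norm in each chart with $|z_{i}|\leq5/2$ is at most $Cr^{\delta}\|f\|$. Since $\delta-2=1/2-\kappa$,
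\begin{gather*}
\langle\ddb(\chi(z_{i})u_{i})\rangle\leq Cr^{1/2-\kappa}\|f\|.
\end{gather*}
Moreover $L_{\eta_{i}}(\chi(z_{i})u_{i})=f_{i}+s_{i}$, where $s_{i}$ is supported in $1\leq|z_{i}|\leq2$ and has $C^{0,\alpha}$ norm at most $C\|f\|$.

The function $f^{\circ}=f-\sum_{i}(f_{i}+s_{i})$ vanishes wherever $|z_{i}|\leq1/4$. So it is a function on $M$, of $C^{0,\alpha}$ norm at most $C\|f\|$. Define
\begin{gather*}
\pop f=\sum_{i}\chi(z_{i})u_{i}+\pi^{\ast}\gop f^{\circ},\qquad\nu_{i}(f)=\lambda_{i}(f^{\circ}).
\end{gather*}
The terms of the sum have disjoint supports, so the first two estimates follow from Lemmas~\ref{netlemma} and~\ref{liftlemma}. The function in the third estimate equals
\begin{gather*}
\sum_{i}(L_{\mu}-L_{\eta_{i}})(\chi(z_{i})u_{i})+(L_{\mu}\pi^{\ast}-\pi^{\ast}\Lambda)\gop f^{\circ}.
\end{gather*}
By \eqref{sizes} and \eqref{tame} the sum has norm at most $C\ep\|f\|$, and Lemma~\ref{liftlemma} bounds the last term.
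\end{proof}

\subsection{}
The main theorem can now be proved.

\begin{Theorem}\label{maintheorem}
Let $(M,\Om)$ be a compact K\"ahler manifold of complex dimension $n$. Suppose that $\F=\K$ and $n\geq3$, or that $\F=-S$ and $n\geq2$. Let $h\in C^{\infty}(M)$ satisfy $h>\F(\Om)$. For every sufficiently small $\ep>0$ there are a blow-up $\pi\colon\hM\to M$ at $N\asymp\ep^{-2n}$ distinct points and a smooth K\"ahler form $\hOm$ on $\hM$ such that
\begin{gather*}
\F(\hOm)=\pi^{\ast}h,\qquad[\hOm]=\pi^{\ast}[\Om]-\sum_{i}t_{i}[E_{i}],\qquad t_{i}\asymp N^{-1/(n-\ell+1)}.
\end{gather*}
The metric $\hOm$ is not locally homogeneous. As $\ep\to0$, $(\hM,\hOm)$ converges to $(M,\Om)$ in the Gromov--Hausdorff sense, and $|\hOm-\Om|_{\Om}\to0$ uniformly outside subsets of $M$ whose volumes tend to zero.
\end{Theorem}

\begin{proof}
For $f$ in the ball $\|f\|\leq\ep^{e}$ of $C^{0,\alpha}(\hM)$, put
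\begin{gather*}
k(f)=\ddb\big(\ep^{e}\pi^{\ast}\gop b+\pop f\big).
\end{gather*}
By Lemmas~\ref{liftlemma} and~\ref{parametrixlemma},
\begin{gather}\label{ksmall}
\langle k(f)\rangle\leq C\ep^{e}r^{1/2-\kappa}\leq Ca^{1/2}.
\end{gather}
So $\Om_{\mu}+k(f)$ is positive for small $\ep$. Define $\rop_{\mu}(f)$ by
\begin{gather}\label{reduction}
\F(\Om_{\mu}+k(f))-\ep^{e}\pi^{\ast}h
=f+\rop_{\mu}(f)+\sum_{i}\big(\ep^{e}\mu_{i}-\ep^{e}\lambda_{i}(b)-\nu_{i}(f)\big)\beta_{i}.
\end{gather}
Since $h=\F(\Om)+b$, the function $\rop_{\mu}(f)$ is the sum of four terms: the error in Lemma~\ref{errorlemma}, the error in Lemma~\ref{liftlemma} for $v=\ep^{e}\gop b$, the error in Lemma~\ref{parametrixlemma}, and the Taylor remainder
\begin{gather*}
\F(\Om_{\mu}+k(f))-\F(\Om_{\mu})-d\F_{\Om_{\mu}}(k(f)).
\end{gather*}
By \eqref{tame} and \eqref{ksmall}, this remainder has norm at most $Ca^{1/2}\ep^{e}$, and Lipschitz constant in $f$ at most $Ca^{1/2}$. Thus $\|\rop_{\mu}(0)\|=o(\ep^{e})$, and $\rop_{\mu}$ has Lipschitz constant $o(1)$ on the ball, uniformly in $\mu$.

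For small $\ep$, the contraction principle gives a unique solution $f_{\mu}$ of $f+\rop_{\mu}(f)=0$ in the ball. It depends continuously on $\mu$, and $\|f_{\mu}\|=o(\ep^{e})$. By \eqref{weights} and the bound on $\nu_{i}$, the continuous map
\begin{gather*}
\mu\longmapsto\big(\lambda_{i}(b)+\ep^{-e}\nu_{i}(f_{\mu})\big)_{1\leq i\leq N}
\end{gather*}
sends the cube $[\mu_{-},\mu_{+}]^{N}$ into itself. By Brouwer's theorem it has a fixed point $\mu$. For this $\mu$ and $f=f_{\mu}$, the right side of \eqref{reduction} vanishes. Hence
\begin{gather*}
\hOm=\ep^{2}\big(\Om_{\mu}+k(f_{\mu})\big)
\end{gather*}
satisfies $\F(\hOm)=\pi^{\ast}h$. Its local potentials are $C^{2\ell,\alpha}$ solutions of a smooth elliptic equation of order $2\ell$, so it is smooth. Its class is as stated, with $t_{i}=2\pi\ep^{2}a_{i}^{2}\asymp\ep^{4n/\kappa}\asymp N^{-2/\kappa}$.

For the remaining claims consider the enlarged metric $\ep^{-2}\hOm$. The curvature of $\eta$ is nonzero along the exceptional divisor, where $\psi=1$. By \eqref{sizes} and \eqref{ksmall}, the norm of the curvature of $\ep^{-2}\hOm$ is comparable to $a^{-2}$ on the $E_{i}$, and is $o(1)$ where $r=1$. So the metric is not locally homogeneous.

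Let $U_{i}=\{|z_{i}|<a^{1/2}\}$. These sets occupy a fraction $O(a^{n})$ of the volume of $M$. Outside them, $\ep^{-2}\hOm$ and $\Om_{\ep}$ agree up to a factor $1+o(1)$. The sets $U_{i}$ and $\pi^{-1}(U_{i})$, and their boundaries, have intrinsic diameters $O(a^{1/2})$, and those with different indices are at distance at least $1$. Hence a path of length $R$, in either metric, can be moved off all of them at a cost $O(a^{1/2})(R+1)$ in length, its endpoints moving by $O(a^{1/2})$. After scaling lengths by $\ep$, the surjection $\pi$ therefore distorts distances by $o(1)$.
\end{proof}

\begin{Corollary}\label{cgcorollary}
Let $(M,\Om)$ be a compact K\"ahler manifold of dimension $n\geq3$, and let $c>\max_{M}\K(\Om)$. Then $(M,\Om)$ is a Gromov--Hausdorff limit of K\"ahler metrics with $\K=c$ on blow-ups of $M$ at finitely many points. The Levi-Civita connection of each of these metrics minimizes $\int\K(\nabla)^{2}$ among all symplectic connections for its K\"ahler form, and its Fedosov star product is closed through third order.
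\end{Corollary}

\begin{proof}
Take $h=c$ in Theorem~\ref{maintheorem}. The minimizing property follows from the Cauchy--Schwarz inequality, because $\int\K(\nabla)$ does not depend on $\nabla$ \cite[Section~4.2]{Fox}. The last claim is the criterion of \cite{LFG1} recalled in the introduction.
\end{proof}

For example, the Fubini--Study metric has $\varphi=\tau-\tau^{2}$, and \eqref{kradial} gives $\K=-(n-1)n(n+1)$. So for $n\geq3$ some blow-ups of $\mathbb{CP}^{n}$ carry moment flat K\"ahler metrics.

\begin{Corollary}\label{csckcorollary}
Let $(M,\Om)$ be a compact K\"ahler manifold of dimension $n\geq2$, and let $c<\min_{M}S(\Om)$. Then $(M,\Om)$ is a Gromov--Hausdorff limit of K\"ahler metrics with $S=c$ on blow-ups of $M$ at finitely many points.
\end{Corollary}

\begin{proof}
Take $\F=-S$ and $h=-c$ in Theorem~\ref{maintheorem}.
\end{proof}

\end{document}
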